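\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ep}{\epsilon}

\begin{document}

\title{Kazhdan constants of optimal order for elementary linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be a finitely generated ring, let $n\geq 3$, and let $d$ be the
minimal number of generators of $EL_n(R)$. We prove that for every
$k\geq d+22(1+d/n)$, the best Kazhdan constant of $EL_n(R)$ over generating
sets of size $k$ is $\sqrt{1-d/k}$, up to absolute constant factors. In
particular, $20d$ generators give a Kazhdan constant which depends neither on
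$R$ nor on $n$. We also show that $SL_n(\Z)$ has a generating pair whose
Kazhdan constant is bounded below independently of $n$. For large $n$, the same
holds for $EL_n(R)$ whenever $R$ is generated by $(1-\delta)n^2$ elements, and
this bound is asymptotically sharp.
\end{abstract}

\section{Introduction}

For a group $\Gamma$ and a subset $S$, put
$$\kappa(\Gamma,S)=\inf_{\rho,v}\ \sup_{s\in S}\|\rho(s)v-v\|,$$
where $\rho$ runs over the unitary representations of $\Gamma$ without
non-zero invariant vectors and $v$ runs over the unit vectors. We say that
$\Gamma$ has Kazhdan constant $(k,\ep)$ if $\kappa(\Gamma,S)\geq\ep$ for some
generating set $S$ with $|S|\leq k$. We write $\kappa_k(\Gamma)$ for the
supremum of such $\ep$, and $d(\Gamma)$ for the minimal number of generators of
$\Gamma$.

The Kazhdan constant of $SL_n(\Z)$ with respect to the elementary matrices has
order $n^{-1/2}$ \cite{Sh,Kas2}. Hadad \cite{Had} found other generating sets,
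of bounded size, whose Kazhdan constants stay away from zero. Our first result
is that two generators are enough.

\begin{thm}\label{main_z}
There is $\ep>0$ such that $SL_n(\Z)$ has Kazhdan constant $(2,\ep)$ for all
$n\geq3$.
\end{thm}

The pair has to be chosen with care: for each fixed $n$, the infimum of the
Kazhdan constants of generating pairs is zero \cite{Ya,GLY}.

The main theorem of \cite{Had} concerns a ring $R$ with $l$ generators and
stable range $r$. It gives one Kazhdan constant $(k,\ep)$ for all the groups
$EL_n(R)$ with $n\geq n_0>r$, where $k$ and $\ep$ depend on $l$ and on a
Kazhdan constant of $EL_{n_0}(R)$. Ershov and Jaikin-Zapirain \cite{EJ} then
proved property $(T)$ for $EL_n(R)$, for every finitely generated ring and
every $n\geq3$, with a constant of order $(n+l)^{-1/2}$ for the elementary
generators. Applied to $EL_3(M_m(R))$, their theorem removes the hypothesis on
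the stable range. The constant obtained in this way still tends to zero as the
number of generators grows. We show that this loss can be avoided, and that the
best constant is governed by $k$ and $d(EL_n(R))$ alone.

\begin{thm}\label{main}
There is an absolute constant $c>0$ with the following property. Let $R$ be a
non-zero finitely generated associative ring with $1$, let $n\geq3$, and put
$d=d(EL_n(R))$. Then for every $k\geq d+22(1+d/n)$,
$$c\,\sqrt{1-d/k}\ \leq\ \kappa_k(EL_n(R))\ \leq\ 3\,\sqrt{1-d/k}.$$
If $n\geq 11(d+1)$, this holds for every $k\geq d+4$.
\end{thm}

In terms of the number of generators of the ring, we find the asymptotic
threshold for every $k\geq2$.

\begin{thm}\label{threshold}
There are absolute constants $c,C>0$ with the following property. Let
$0<\delta<1$, $k\geq2$ and $n\geq C\delta^{-2}$. If $R$ is generated by
$$l\leq(1-\delta)(k-1)n^2$$
elements, then $EL_n(R)$ has Kazhdan constant $(k,c\delta^2)$. On the other
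hand, if $n\geq3$ and $l>(k-1)(n^2-1)$, then $EL_n(\Z[x_1,\dots,x_l])$ is not
generated by $k$ elements.
\end{thm}

These results give one value of $\ep$ for all rings and all $n$:

\begin{cor}\label{cor_rings}
There are absolute constants $\ep,C>0$ such that for every non-zero ring $R$
generated by $l\geq1$ elements and every $n\geq3$, the group $\Gamma=EL_n(R)$
has Kazhdan constant $(k,\ep)$ for
$$k=20\,d(\Gamma)\qquad\text{and for}\qquad
k=3\left\lceil\frac{l}{(n-1)(n-2)}\right\rceil+2 .$$
If $n\geq C\sqrt l$, it has Kazhdan constant $(2,\ep)$.
\end{cor}

This covers $SL_n(\Z[x_1,\dots,x_l])$, and $SL_n(\mathcal O)$ for the ring of
integers $\mathcal O$ of any number field, since these groups are generated by
elementary matrices \cite{Sus,BMS}. For finite rings we get:

\begin{cor}\label{cor_finite}
There is an absolute constant $\ep>0$ such that the following hold for every
finite field $\F$.
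\begin{enumerate}
\item[(a)] For every $n\geq2$, the group $PSL_n(\F)$ has a generating pair
whose $4$-regular Cayley graph has normalized spectral gap at least $\ep$.
\item[(b)] If $n\geq3$ and $PSL_n(\F)^m$ is generated by $d$ elements, then it
has a symmetric generating multiset of size at most $80d$ with normalized
spectral gap at least $\ep$.
\end{enumerate}
\end{cor}

Part (a) was known with a bounded number of generators \cite{Kas1,KLN}, and
with two generators for bounded $n$ \cite{BGGT}. Whether two generators suffice
for all finite simple groups is recorded as open by Lubotzky and Shomroni
\cite{LS}. They conjecture that (b), with $O(d)$ generators, holds for powers
of every non-abelian finite simple group, and they prove it for groups of Lie
type with a gap of order $d^{-\log_23}$. Salehi Golsefidy and Li obtained a gap
independent of $d$ for $SL_n(\F_p)^m$, where $n\geq3$ and $p\geq5$, with
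constants depending on $n$ and $p$ (see \cite[Theorem 1.3]{LS}).

\begin{rem}
One would like to have $\kappa_k(EL_n(R))\geq c\sqrt{(k-d+1)/k}$ for all
$k\geq d$. This is false: in Section \ref{range} we show that it fails for
$k=d$, and also for $n=3$ and $k=d+\lfloor\sqrt d\rfloor$. We do not know
whether the term $d/n$ in Theorem \ref{main} or the factor $\delta^2$ in
Theorem \ref{threshold} has the right order, and we do not determine the best
absolute constants.
\end{rem}

The idea of the proof is that one matrix can store about $n^2$ elements of $R$,
and that a vector which is almost invariant under this matrix and under
$SL_n(\Z)$ is almost invariant under the elementary matrices of the whole
subring they generate. We store the generators of $R$ with some redundancy,
using an error-correcting code. The main estimate is Proposition
\ref{relative}. It adapts the argument of Burger \cite{Bu}, Shalom \cite{Sh}
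and Kassabov \cite{Kas1} for relative property $(T)$, with an averaging step
that removes the dependence on the number of generators. The use of matrix
rings is due to Kassabov \cite{Kas1}, and we rely throughout on \cite{EJ}. The
link between codes and expansion in abelian groups is classical \cite{AR,ALW}.
Averaging over $\{0,1\}$-vectors is used for the additive group $M_r(\Z)$ by
Jiang \cite[Section 3]{Ji}.

\section{Background}

We write $A\ll B$ if $A\leq CB$ for an absolute constant $C$. Commutators are
$[g,h]=ghg^{-1}h^{-1}$. Characters of abelian groups take values in
$\mathbb R/\Z$.

\subsection{Property $(T)$}

Let $(\rho,\HH)$ be a unitary representation of a countable group $\Gamma$, and
let $v\in\HH$ be a unit vector. For a subset $X$ and a subgroup $H$ of
$\Gamma$, put
$$\partial(X)=\sup_{g\in X}\|\rho(g)v-v\|,\qquad
\Delta(H)=\operatorname{dist}(v,\HH^H).$$
Every inequality involving $\partial$ is asserted for all $\rho$ and $v$. We
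use freely that $\partial(gh)\leq\partial(g)+\partial(h)$ and
$\partial(g^{-1})=\partial(g)$. The next lemma is standard (see \cite{BHV}).

\begin{lem}\label{basic}
\begin{enumerate}
\item[(a)] $\Delta(H)\leq\partial(H)\leq2\Delta(H)$.
\item[(b)] If $X\subseteq H$ and $\kappa(H,X)\geq\kappa>0$, then
$\partial(H)\leq2\partial(X)/\kappa$.
\item[(c)] If $\partial(\Gamma)\leq M\partial(S)$ for all $\rho$ and $v$, then
$\kappa(\Gamma,S)\geq1/M$.
\item[(d)] Every proper subgroup $H<\Gamma$ fixes a unit vector in some
representation of $\Gamma$ without non-zero invariant vectors. In particular,
if $\kappa(\Gamma,S)>0$ then $S$ generates $\Gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
The shortest vector in the closed convex hull of $\rho(H)v$ is $H$-invariant
and lies within $\partial(H)$ of $v$. The component of $v$ orthogonal to
$\HH^H$ has norm $\Delta(H)$, and each element of $H$ moves it exactly as much
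as it moves $v$. These two facts give (a) and (b). For (c), note that
$\Delta(\Gamma)=1$ if $\HH^\Gamma=0$. For (d), project
$\delta_H\in\ell^2(\Gamma/H)$ onto the orthogonal complement of the invariant
vectors.
\end{proof}

If $A\leq\Gamma$ is abelian, let $\mu$ be the spectral measure of $v$ on the
dual group $\widehat A$. For every subgroup $B\leq A$,
\begin{equation}\label{spectral}
\Delta(B)^2=\mu\{\chi\in\widehat A:\chi|_B\neq0\}.
\end{equation}

\begin{lem}\label{average}
Let $B_1,\dots,B_p$ be subgroups of an abelian group $A\leq\Gamma$. If every
non-zero character of $A$ is non-zero on at least $\theta p$ of them, then
$\partial(A)\leq2\theta^{-1/2}\max_j\partial(B_j)$.
\end{lem}

\begin{proof}
By (\ref{spectral}), $\theta p\,\Delta(A)^2\leq\sum_j\Delta(B_j)^2$. Now use
Lemma \ref{basic}(a).
\end{proof}

If the $B_j$ generate $A$, one may always take $\theta=1/p$. Larger values of
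$\theta$ will often come from the following observation.

\begin{lem}\label{half}
Let $x_1,\dots,x_p$ generate an abelian group $V$. Then a coset of a proper
subgroup of $V$ contains $\sum_i\xi_ix_i$ for at most half of the vectors
$\xi\in\{0,1\}^p$.
\end{lem}

\begin{proof}
Some $x_i$ is outside the subgroup. Of two vectors $\xi$ which differ only in
the $i$-th place, at most one gives an element of the coset.
\end{proof}

To pass from Kazhdan constants to spectral gaps we use weights.

\begin{lem}\label{weights}
For $S=(s_1,\dots,s_k)$ there are $\omega_i\geq0$ with $\sum_i\omega_i=1$ such
that $\sum_i\omega_i\partial(s_i)^2\geq\kappa(\Gamma,S)^2$ whenever
$\HH^\Gamma=0$.
\end{lem}

\begin{proof}
The vectors $(\partial(s_i)^2)_i$ arising from such representations form a
convex subset of $\mathbb R^k$, as one sees by taking direct sums. It is
disjoint from the open convex set $\{x:\max_ix_i<\kappa(\Gamma,S)^2\}$. A
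separating functional has non-negative coefficients, and we normalize it.
\end{proof}

\subsection{$EL_n(R)$ and Property $(T)$}

Rings are associative and finitely generated, with $1$, and subrings contain
$1$. We write $e_{ij}(r)$ for the elementary matrices, $EL_n(R)$ for the group
they generate, and $e_i$ for the standard columns. For
$J\subseteq\{1,\dots,n\}$, let $EL_J(R)$ be generated by the $e_{ij}(r)$ with
$i,j\in J$. For $m<n$ we regard $EL_m(R)$ as $EL_{\{1,\dots,m\}}(R)$.

We denote by $\Lambda$ the image of $SL_n(\Z)=EL_n(\Z)$ in $EL_n(R)$. For
$n\geq3$, each $e_{ij}(r)$ is conjugate to $e_{12}(r)$ by a signed permutation
matrix in $\Lambda$.

We need two results from \cite[Theorems 1.1 and 5.5]{EJ}.

\begin{thm}[Ershov and Jaikin-Zapirain]\label{EJ}
\begin{enumerate}
\item[(a)] $EL_n(R)$ has property $(T)$ for every $n\geq3$.
\item[(b)] Let $\Gamma$ be generated by abelian subgroups $X_{ij}$,
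$1\leq i\neq j\leq3$. Suppose that for all distinct $i,j,k$,
$$[X_{ij},X_{ik}]=[X_{ji},X_{ki}]=1,\qquad[X_{ij},X_{jk}]=X_{ik}.$$
Then $\kappa(\Gamma,\bigcup X_{ij})\geq1/8$.
\end{enumerate}
\end{thm}

Let $U_i=\langle e_{ij}(R):j\neq i\rangle$ and
$U_i'=\langle e_{ji}(R):j\neq i\rangle$ be the $i$-th row group and column
group. Both are abelian.

\begin{lem}\label{rowcol}
For $n\geq3$ and every $i$, we have
$\partial(EL_n(R))\leq64\,\partial(U_i\cup U_i')$.
\end{lem}

\begin{proof}
Choose $j\neq i$. Put $I_1=\{j\}$ and $I_3=\{i\}$, and let $I_2$ consist of the
other indices. Let $X_{\alpha\beta}$ be generated by the elementary matrices
with row in $I_\alpha$ and column in $I_\beta$. These groups satisfy the
hypotheses of Theorem \ref{EJ}(b), and four of them lie in $U_i\cup U_i'$. An
element of $X_{12}$ has the form $1+e_jy$, with $y$ a row supported on $I_2$,
and it equals $[e_{ji}(1),1+e_iy]$. Similarly, each element of $X_{21}$ is a
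commutator of an element of $U_i'$ with $e_{ij}(1)$. Hence
$\partial(\bigcup X_{\alpha\beta})\leq4\partial(U_i\cup U_i')$, and Lemma
\ref{basic}(b) applies.
\end{proof}

\begin{lem}\label{glue}
Suppose that $J_1,\dots,J_p$ have an index in common and that their union $J$
has at least three elements. Then
$\partial(EL_J(R))\ll\sqrt p\,\max_j\partial(EL_{J_j}(R))$.
\end{lem}

\begin{proof}
Let $i$ be the common index. The $i$-th row group of $EL_J(R)$ is generated by
those of the groups $EL_{J_j}(R)$, and likewise for columns. Apply Lemma
\ref{average} with $\theta=1/p$, and then Lemma \ref{rowcol}.
\end{proof}

\subsection{Numbers of generators}

The upper bound in Theorem \ref{main} holds for every group.

\begin{lem}\label{upper}
If $k\geq d=d(\Gamma)\geq1$, then $\kappa_k(\Gamma)\leq2\sqrt{(k-d+1)/k}$.
\end{lem}

\begin{proof}
Let $S=(s_1,\dots,s_k)$, with repetitions allowed. For each set $T$ of $d-1$
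indices, the elements $s_i$ with $i\in T$ generate a proper subgroup. So they
fix a unit vector $v_T$ in a representation without invariant vectors. Let $v$
be the normalized direct sum of all the $v_T$. A given $i$ lies outside a
proportion $(k-d+1)/k$ of the sets $T$, so $\partial(s_i)^2\leq4(k-d+1)/k$.
\end{proof}

The next two lemmas compare generators of the group with generators of the
ring.

\begin{lem}\label{ringgen}
If $EL_n(R)$ is generated by $g_1,\dots,g_d$, then $R$ is generated by
$(d+1)n^2$ elements.
\end{lem}

\begin{proof}
Let $R'$ be generated by the entries of $g_1,\dots,g_d$ and of
$g_0=(g_1\cdots g_d)^{-1}$. Since
$g_i^{-1}=g_{i+1}\cdots g_d\,g_0\,g_1\cdots g_{i-1}$, every element of
$EL_n(R)$ has its entries in $R'$. Hence $R'=R$.
\end{proof}

For a matrix $h$, let $R_h$ be the subring of $R$ generated by its entries.

\begin{lem}\label{store}
Any $m(m-1)$ elements of $R$ lie in $R_h$ for some $h\in EL_m(R)$.
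\end{lem}

\begin{proof}
Use them as the off-diagonal entries of a lower unitriangular matrix $L$ and an
upper unitriangular matrix $U$, and put $h=LU$. For $i\neq j$, the element
$h_{ij}-\sum_{p<\min(i,j)}L_{ip}U_{pj}$ equals $U_{ij}$ if $i<j$, and equals
$L_{ij}$ if $i>j$. By induction on $\min(i,j)$, all entries of $L$ and $U$ lie
in $R_h$.
\end{proof}

\section{Proof of Theorem \ref{main_z}}

We prove a stronger statement, in which the second generator may be multiplied
by an arbitrary matrix supported on most of the coordinates. This freedom will
be needed for Theorem \ref{threshold}.

\begin{prop}\label{pair}
Let $N\geq7$ be a prime and let $n\geq2(N+9)^2$. There are $a,b\in SL_n(\Z)$
and an integer $m$ with $(1-11/N)n\leq m<n$, such that for every ring $R$ and
every $h\in EL_m(R)$ we have, in $EL_n(R)$,
$$\partial(\Lambda)\ll N^{3/2}\,\partial(\{a,bh\}).$$
\end{prop}

\begin{proof}
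Let $u$ be the largest even integer with $(N+9)u\leq n$. Then $u\geq2(N+9)$, so
$n<(N+9)(u+2)\leq(N+10)u$. Put $m=(N-1)u$, which satisfies the stated bounds.
Let $I$ be the set of the last $n-m$ indices, so that $10u\leq|I|<11u$. Let
$B_1,\dots,B_{10}$ be the first ten consecutive blocks of $u$ indices in $I$.
For $Y\in M_u(\Z)$, write $E_{ij}(Y)$ for the block elementary matrix with $Y$
in position $(B_i,B_j)$.

Let $P\in GL_u(\Z)$ be the permutation matrix of the cycle $(1\,2\cdots u)$,
and let $Q=e_{12}(1)\in GL_u(\Z)$. They generate the ring $M_u(\Z)$, because
the products $P^i(Q-1)P^j$ are the matrix units. We define five matrices, each
acting as the identity on the coordinates not mentioned.
\begin{itemize}
\item $b$ shifts the coordinates in $I$ cyclically by $u$ places. Thus it
carries $B_j$ to $B_{j+1}$ for $j\leq9$. It has determinant $1$, as $u$ is
even.
\item $\tau_4$ is the block matrix
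$\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ on $B_1,B_2$. It
has order $4$.
\item $\tau_3$ is the block matrix
$\left(\begin{smallmatrix}0&-1\\1&-1\end{smallmatrix}\right)$ on $B_3,B_4$. It
has order $3$.
\item $\tau_5$ maps the blocks $B_5\to B_6\to B_7\to B_8\to B_9\to B_5$ by
$P,P^{-1},Q,Q^{-1},1$ respectively. It has order $5$.
\item $\sigma$ cyclically permutes $N$ blocks of size $u$, namely $B_{10}$ and
the $N-1$ consecutive blocks which make up $\{1,\dots,m\}$. It has order $N$.
\end{itemize}
All of them lie in $SL_n(\Z)$. Put $a=\tau_4\tau_3\tau_5\sigma$ and
$\eta=\partial(\{a,bh\})$.

The four factors of $a$ commute and have coprime orders. So each is a power
$a^j$ with $0\leq j<60N$, and has displacement at most $60N\eta$. Moreover, $h$
commutes with $EL_I(\Z)$, which contains $b$. Therefore
\begin{equation}\label{shift}
\partial(b^jgb^{-j})\leq\partial(g)+2|j|\eta\qquad(g\in EL_I(\Z),\ j\in\Z).
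\end{equation}

Direct multiplication gives
$$\tau_4\cdot b^{-2}\tau_3b^2=E_{12}(-1),\qquad
\tau_4E_{12}(-1)\tau_4^{-1}=E_{21}(1).$$
Shifting these by (\ref{shift}) and taking a bounded number of commutators, we
get $\partial(E_{ij}(1))\ll N\eta$ for all $1\leq i\neq j\leq10$. Next,
$$\tau_5E_{51}(1)\tau_5^{-1}=E_{61}(P),\qquad
\tau_5E_{71}(1)\tau_5^{-1}=E_{81}(Q).$$
We may conjugate these by signed block permutation matrices, which are words of
bounded length in the $E_{ij}(1)$. Hence $\partial(E_{ij}(Y))\ll N\eta$ for
$Y\in\{1,P,Q\}$ and all $i\neq j$.

Let $J=B_1\cup B_2\cup B_3$. The group $EL_J(\Z)=EL_3(M_u(\Z))$ is the image of
$EL_3(\Z\langle x,y\rangle)$ under $x\mapsto P$, $y\mapsto Q$. The latter group
does not depend on $n$. It has property $(T)$ by Theorem \ref{EJ}(a), and it is
generated by the $e_{ij}(1)$, $e_{ij}(x)$ and $e_{ij}(y)$. So Lemma
\ref{basic}(b) gives $\partial(EL_J(\Z))\ll N\eta$.

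The sets $b^jJ$, $0\leq j\leq8$, cover $I$, and consecutive ones intersect. By
(\ref{shift}) and eight applications of Lemma \ref{glue} with $p=2$, we obtain
$\partial(EL_I(\Z))\ll N\eta$.

Finally, $\tau_4\tau_3\tau_5\in EL_I(\Z)$, so
$a^jEL_I(\Z)a^{-j}=EL_{\sigma^jI}(\Z)$. Thus
$\partial(EL_{\sigma^jI}(\Z))\ll N\eta$ for $0\leq j<N$. The $N$ sets
$\sigma^jI$ all contain $B_1$, and they cover $\{1,\dots,n\}$. Lemma \ref{glue}
gives $\partial(\Lambda)\ll N^{3/2}\eta$.
\end{proof}

For $n\geq512$, Theorem \ref{main_z} follows by taking $N=7$, $R=\Z$ and $h=1$,
and using Lemma \ref{basic}(c). Each of the finitely many remaining groups has
property $(T)$, so it is enough to know that it is generated by two elements.
One may take $e_{12}(1)$ and a signed cyclic permutation matrix: conjugation
produces $e_{i,i+1}(\pm1)$ for all $i$ modulo $n$, and commutators of these
produce all elementary matrices. \qed

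\section{Proof of Theorem \ref{main}}

Throughout this section $n\geq3$ and $\Gamma=EL_n(R)$. By Theorem \ref{main_z}
and Lemma \ref{basic}(b), two generators control $\partial(\Lambda)$. The other
generators will be chosen to control $\partial(e_{12}(R))$. We first check that
this is enough.

\begin{lem}\label{root}
$\partial(\Gamma)\ll\partial(\Lambda)+\partial(e_{12}(R))$.
\end{lem}

\begin{proof}
For a column $w\in R^{n-1}$, put $\gamma(w)=1+we_n^T$. These matrices form the
group $U_n'$, and
\begin{equation}\label{conj}
g\,\gamma(w)\,g^{-1}=\gamma(gw)\qquad(g\in EL_{n-1}(R)).
\end{equation}
A non-zero $z\in\{0,1\}^{n-1}$ is the first column of a matrix in
$SL_{n-1}(\Z)$. So the group $\gamma(zR)$ is conjugate to $e_{12}(R)$ under
$\Lambda$. If $\chi$ is a non-zero character of $R^{n-1}$, the vectors
$z\in\Z^{n-1}$ with $\chi(zR)=0$ form a proper subgroup. By Lemmas \ref{half}
and \ref{average}, $\partial(U_n')\ll\partial(\Lambda)+\partial(e_{12}(R))$.
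The same argument applies to $U_n$, and Lemma \ref{rowcol} finishes the proof.
\end{proof}

The next proposition passes from an additive group to the ring it generates.
The point is that its constant does not depend on the rank of $V$.

\begin{prop}\label{relative}
Let $V$ be a finitely generated additive subgroup of $R$ with $1\in V$, and let
$R_V$ be the subring it generates. Then
$$\partial(e_{13}(R_V))\leq34\max_{1\leq i\neq j\leq3}\partial(e_{ij}(V)).$$
\end{prop}

\begin{proof}
We may assume that $R=R_V$. Let $\eta$ be the maximum on the right. The abelian
group $A=e_{13}(R)e_{23}(R)\cong R^2$ is normal in
$H=\langle A,e_{12}(V),e_{21}(V)\rangle$. Hence $(\HH^A)^\perp$ is
$H$-invariant. The component of $v$ in this subspace has norm $\Delta(A)$, and
elements of $H$ move it no more than they move $v$. It is therefore enough to
prove that $\eta\geq1/17$ for every representation of $H$ with $\HH^A=0$.
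Indeed, in general this gives $\Delta(A)\leq17\eta$, and so
$\partial(A)\leq34\eta$.

Let $\mu$ be the spectral measure of $v$ on
$\widehat A=\widehat R\times\widehat R$. Then $\mu(\{0\})=0$. For
$\chi\in\widehat R$ and $x\in V$, put $\chi^x(r)=\chi(xr)$. Conjugation by
$e_{12}(x)$ acts on $A$ by $(r_1,r_2)\mapsto(r_1+xr_2,r_2)$, and the dual map is
$$T_x(\chi_1,\chi_2)=(\chi_1,\chi_2+\chi_1^x).$$
Since $e_{12}(x)$ moves $v$ by at most $\eta$, every Borel set $E$ satisfies
\begin{equation}\label{almost}
|\mu(T_x^{-1}E)-\mu(E)|\leq2\eta\qquad(x\in V).
\end{equation}
The same holds with the two coordinates interchanged, using $e_{21}(x)$.

For $j\geq1$, let $V^{(j)}$ be the additive span of the products of $j$
elements of $V$. These groups increase with $j$, and their union is $R$. Let
$\nu(\chi)$ be the least $j$ with $\chi(V^{(j)})\neq0$, and put
$\nu(0)=\infty$. If $2\leq\nu(\chi)=j<\infty$, then $\nu(\chi^x)\geq j-1$ for
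all $x\in V$, and
\begin{equation}\label{proper}
\{x\in V:\chi^x(V^{(j-1)})=0\}\ \text{ is a proper subgroup of }V,
\end{equation}
because the sets $xV^{(j-1)}$ span $V^{(j)}$.

Write $\nu_i=\nu(\chi_i)$, and divide $\widehat A\setminus\{0\}$ into four sets:
\begin{align*}
Z&=\{\min(\nu_1,\nu_2)=1\},& E_=&=\{2\leq\nu_1=\nu_2<\infty\},\\
E_<&=\{2\leq\nu_1<\nu_2\},& E_>&=\{2\leq\nu_2<\nu_1\}.
\end{align*}
By (\ref{spectral}),
$\mu(Z)\leq\Delta(e_{13}(V))^2+\Delta(e_{23}(V))^2\leq2\eta^2$.

Put $F=E_<\cup E_=$ and $F'=\{2\leq\nu_1<\infty,\ \nu_2=\nu_1-1\}$. The set
$$F\cup F'=\{2\leq\nu_1<\infty,\ \nu_2\geq\nu_1-1\}$$
is invariant under every $T_x$. A point $(\chi_1,\chi_2)$ of this set is sent
into $F$ by $T_x$ exactly when $\chi_2+\chi_1^x$ vanishes on $V^{(\nu_1-1)}$.
By (\ref{proper}), the set of such $x$ is empty or is a coset of a proper
subgroup of $V$. Now let $x$ be a uniformly random $\{0,1\}$-combination of a
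fixed finite generating set of $V$. By (\ref{almost}) and Lemma \ref{half},
$$\mu(F)-2\eta\leq\mathbb E_x\,\mu(T_x^{-1}F)
\leq\tfrac12\bigl(\mu(F)+\mu(F')\bigr).$$
So $\mu(F)\leq\mu(F')+4\eta$. As $F'\subseteq E_>\cup Z$, this gives the first
of the following inequalities, and the second follows by symmetry:
\begin{align*}
\mu(E_<)+\mu(E_=)&\leq\mu(E_>)+2\eta^2+4\eta,\\
\mu(E_>)+\mu(E_=)&\leq\mu(E_<)+2\eta^2+4\eta.
\end{align*}
Adding them, we get $\mu(E_=)\leq2\eta^2+4\eta$. The map $T_1$ sends $E_<$ into
$E_=$, so $\mu(E_<)\leq\mu(E_=)+2\eta$. The same bound holds for $E_>$.
Altogether,
$$1\leq2\eta^2+3(2\eta^2+4\eta)+4\eta=8\eta^2+16\eta,$$
which forces $\eta>1/17$.
\end{proof}

Let $V$ be any finitely generated additive subgroup of $R$. Applying the
proposition to $V+\Z\cdot1$ and conjugating by $\Lambda$, we get
\begin{equation}\label{closure}
\partial(e_{12}(R_V))\ll\partial(\Lambda)+\partial(e_{12}(V)).
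\end{equation}
We can now recover everything that is stored in one matrix.

\begin{lem}\label{read}
For every $h\in EL_{n-1}(R)$, we have
$\partial(e_{12}(R_h))\ll\partial(\Lambda)+\partial(h)$.
\end{lem}

\begin{proof}
Put $\eta=\partial(\Lambda)+\partial(h)$. Let $y$ be a row and $z$ a column in
$\Z^{n-1}$, and put $w=hz$. By (\ref{conj}), $\gamma(w)=h\gamma(z)h^{-1}$, so
$\partial(\gamma(w))\leq2\eta$. Let $y'$ be $y$ with its first entry replaced
by $0$. Again by (\ref{conj}),
$$[1+e_1y',\gamma(w)]=e_{1n}(y'w),\qquad
[e_{21}(y_1),\gamma(w)]=e_{2n}(y_1w_1).$$
Since $yhz=y'w+y_1w_1$, it follows that $\partial(e_{12}(yhz))\ll\eta$.
Replacing $y$ by its multiples gives $\partial(e_{12}(\Z\,yhz))\ll\eta$.

Let $V$ be the additive span of the entries of $h$, and let $\chi$ be a
non-zero character of $V$. By Lemma \ref{half}, the homomorphism
$y\mapsto\chi(yhz)$ is non-zero for at least half of the $z\in\{0,1\}^{n-1}$.
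For each such $z$, it is non-zero at no fewer than half of the
$y\in\{0,1\}^{n-1}$. So Lemma \ref{average}, with $\theta=1/4$, gives
$\partial(e_{12}(V))\ll\eta$. Now apply (\ref{closure}).
\end{proof}

\begin{prop}\label{assemble}
Let $V_1,\dots,V_p$ be finitely generated additive subgroups of $R$ whose sum
$V$ generates the ring $R$. Suppose that every non-zero character of $V$ is
non-zero on at least $\theta p$ of them, where $0<\theta\leq1$. If
$h_j\in EL_{n-1}(R)$ and $V_j\subseteq R_{h_j}$ for all $j$, then
$$\partial(\Gamma)\ll\theta^{-1/2}
\bigl(\partial(\Lambda)+\max_j\partial(h_j)\bigr).$$
\end{prop}

\begin{proof}
Lemma \ref{read} bounds each $\partial(e_{12}(V_j))$, and Lemma \ref{average}
then bounds $\partial(e_{12}(V))$. Next, (\ref{closure}) bounds
$\partial(e_{12}(R))$, and Lemma \ref{root} bounds $\partial(\Gamma)$. The
factor $\theta^{-1/2}$ enters only in the second step.
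\end{proof}

To make $\theta$ large, we need a code over $\Z$ which is good modulo all
primes at once. We combine a Cauchy matrix with the Gilbert--Varshamov
argument.

\begin{lem}\label{code}
Let $s\geq2$, $q\geq1$ and $t\geq0$ be integers, with $t=0$ or $q\leq2^st$.
There are subgroups $W_1,\dots,W_{q+2t}$ of $\Z^{qs}$, each generated by $s$
elements, such that every non-zero character of $\Z^{qs}$ is non-zero on more
than $t/4$ of them.
\end{lem}

\begin{proof}
For $t=0$, take the $q$ coordinate blocks. Let $t\geq1$ and put
$w=\lfloor t/4\rfloor$. We will choose integer matrices $M$ and $M'$ of size
$ts\times qs$. Divide the rows of the identity matrix $I_{qs}$, of $M$ and of
$M'$ into consecutive blocks of $s$ rows, and let the $W_j$ be the spans of
these blocks.

Every proper subgroup of $\Z^{qs}$ lies in the kernel of a non-zero
homomorphism to some $\F_p$. So it is enough to show that for every prime $p$
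and every non-zero $x\in\F_p^{qs}$, the vector $(x,Mx,M'x)$ has more than $w$
non-zero blocks.

Let $M=K\otimes I_s$, where $K_{ij}=(q+t)!/(i+j)$ for $1\leq i\leq t$ and
$1\leq j\leq q$. If $p>q+t$, then $K$ is a non-zero multiple of a Cauchy matrix
over $\F_p$, so all its square submatrices are invertible. Hence, if $x$ has
$j\leq t$ non-zero blocks, then $Mx$ has at most $j-1$ zero blocks. It follows
that $(x,Mx)$ always has more than $t$ non-zero blocks.

For $p\leq q+t$, choose $M'$ uniformly at random modulo $p$. There are at most
$\binom{q+t}{w}p^{sw}$ pairs $(x,y)$ with $x\neq0$ and at most $w$ non-zero
blocks in total. Each satisfies $M'x=y$ with probability $p^{-st}$. If $w=0$
there are no such pairs. Otherwise, since $(e(q+t)/w)^w$ increases with $w$ for
$w\leq q+t$, and $4e(2^s+1)<8^s$ for $s\geq2$,
$$\binom{q+t}{w}\leq\left(\frac{4e(q+t)}{t}\right)^{t/4}
\leq\bigl(4e(2^s+1)\bigr)^{t/4}<2^{3st/4}\leq p^{s(t-w)}.$$
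So a suitable $M'$ exists modulo $p$. By the Chinese remainder theorem, one
integer matrix $M'$ serves for all $p\leq q+t$.
\end{proof}

\begin{prop}\label{construct}
Put $s=(n-1)(n-2)$, and let $q$ and $t$ be as in Lemma \ref{code}. If $R$ is
generated by $qs$ elements, then
$$\kappa_{q+2t+2}(\Gamma)\gg\sqrt{\frac{t+1}{q+2t}}.$$
\end{prop}

\begin{proof}
Send the standard basis of $\Z^{qs}$ to the generators of $R$, and let $V_j$ be
the image of $W_j$. A non-zero character of $\sum_jV_j$ is non-zero on at least
$\lfloor t/4\rfloor+1\geq(t+1)/4$ of the $V_j$. By Lemma \ref{store}, there are
$h_j\in EL_{n-1}(R)$ with $V_j\subseteq R_{h_j}$. Let $S$ consist of the $h_j$
and of the image of the pair from Theorem \ref{main_z}. Then
$\partial(\Lambda)\ll\partial(S)$. The result follows from Proposition
\ref{assemble}, with $\theta=(t+1)/(4(q+2t))$, and Lemma \ref{basic}(c).
\end{proof}

We can now prove Theorem \ref{main}. The upper bound follows from Lemma
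\ref{upper}, as $k-d+1\leq2(k-d)$. For the lower bound, put $s=(n-1)(n-2)$ and
$q=\lceil(d+1)n^2/s\rceil$. By Lemma \ref{ringgen}, $R$ is generated by $qs$
elements. For $n\geq3$ we have $n^2/s\leq1+11/n$, and so
$$q\leq(d+1)(1+11/n)+1\leq d+11d/n+6.$$
Suppose that $k-d\geq22(1+d/n)$, and put $t=\lfloor(k-d)/4\rfloor$. Then
$$q+2t+2\leq d+(11d/n+8)+(k-d)/2\leq k.$$
Also $t\geq4+5d/n$ and $2^s\geq n$, so $2^st\geq5d+12\geq q$. Since
$t+1\geq(k-d)/4$ and $q+2t\leq k$, Proposition \ref{construct} gives
$\kappa_k(\Gamma)\gg\sqrt{(k-d)/k}$.

Finally, let $n\geq11(d+1)$. Then $22(1+d/n)<24$, so only the values
$d+4\leq k<d+24$ remain. Here $q\leq d+2$, and Proposition \ref{construct} with
$t=0$ gives $\kappa_k(\Gamma)\gg(d+2)^{-1/2}\gg\sqrt{1-d/k}$. \qed

\section{Proofs of Theorem \ref{threshold} and the corollaries}

\begin{proof}[Proof of Theorem \ref{threshold}]
Choose a prime $N$ with $44/\delta\leq N\leq100/\delta$. If $C$ is large enough,
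then $n\geq2(N+9)^2$ and $n\geq20/\delta$. Let $a$, $b$ and $m$ be given by
Proposition \ref{pair}. Then $m-1\geq(1-\delta/4)n-1\geq(1-\delta/3)n$, and so
$$s:=(n-1)(n-2)\geq m(m-1)\geq(1-2\delta/3)n^2.$$

Suppose first that $k\leq30/\delta$. Since $l\leq(k-1)m(m-1)$, we can divide
the generators of $R$ into $k-1$ lists of length at most $m(m-1)$. Let $V_j$ be
the additive span of the $j$-th list. By Lemma \ref{store}, there is
$h_j\in EL_m(R)$ with $V_j\subseteq R_{h_j}$. Put
$$S=\{a,\ bh_1,\ h_2,\dots,h_{k-1}\}.$$
Proposition \ref{pair} gives $\partial(\Lambda)\ll N^{3/2}\partial(S)$. As
$b\in\Lambda$, the same bound holds for $\partial(h_1)$. Proposition
\ref{assemble}, with $\theta=1/(k-1)$, now gives
$$\partial(EL_n(R))\ll\sqrt k\,N^{3/2}\partial(S)\ll\delta^{-2}\partial(S),$$
and Lemma \ref{basic}(c) applies.

Suppose next that $k>30/\delta$. Put $q=\lceil(1-\delta/3)k\rceil$ and
$t=\lfloor\delta k/10\rfloor$. Then $qs\geq(1-\delta)kn^2\geq l$ and
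$q+2t+2\leq k-2\delta k/15+3\leq k$. Moreover $t\geq\delta k/20$, so
$q\leq k\leq nt\leq2^st$. By Proposition \ref{construct},
$\kappa_k(EL_n(R))\gg\sqrt\delta\geq\delta^2$.

For the last assertion, choose a prime $p\nmid n$. Let $W$ be the space of
$n\times n$ matrices of trace zero over $\F_p$, on which $SL_n(\F_p)$ acts by
conjugation. The group $EL_n(\Z[x_1,\dots,x_l])$ maps onto
$$SL_n\bigl(\F_p[x_1,\dots,x_l]/(x_1,\dots,x_l)^2\bigr)
=W^l\rtimes SL_n(\F_p),$$
since this ring is local. Each $\lambda\in\F_p^l$ defines an affine action of
the quotient on $W$, in which $(y,g)$ sends $w$ to $\sum_j\lambda_jy_j+g\cdot w$.
Suppose that $k$ elements generate the quotient. The condition that they all
fix $w$ is a system of $k(n^2-1)$ homogeneous linear equations in the $l+n^2-1$
coordinates of $(\lambda,w)$. If $l>(k-1)(n^2-1)$, it has a non-zero solution,
and then the whole group fixes $w$. If $\lambda\neq0$, this is impossible
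because the action is transitive. If $\lambda=0$, then $w$ is a non-zero scalar
matrix of trace zero, which is impossible because $p\nmid n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rings}]
The group is not abelian, so $d=d(\Gamma)\geq2$ and $20d\geq d+22(1+d/3)$. Thus
Theorem \ref{main} applies with $k=20d$. The second value of $k$ comes from
Proposition \ref{construct} with $t=q=\lceil l/s\rceil$. The last statement is
Theorem \ref{threshold} with $k=2$ and $\delta=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_finite}]
The normalized spectral gap of a symmetric multiset $S$ is the infimum of
$\frac1{2|S|}\sum_{s\in S}\partial(s)^2$ over representations without invariant
vectors. Both this gap and Kazhdan constants can only increase on passing to a
quotient.

(a) The ring $\F$ is generated by one element, so Corollary \ref{cor_rings}
covers all $n\geq C$. By \cite{BGGT}, a random pair in a finite simple group of
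Lie type of bounded rank has spectral gap bounded below, with probability
tending to $1$ as the order grows. This leaves finitely many groups
$PSL_n(\F)$, each of which is generated by two elements.

(b) The group $SL_n(\F)^m=EL_n(\F^m)$ is a perfect central extension of
$PSL_n(\F)^m$, so it is also generated by $d$ elements. By Corollary
\ref{cor_rings}, it has generators $s_1,\dots,s_k$ with $k\leq20d$ and Kazhdan
constant at least an absolute $\ep_0>0$. Let $\omega_i$ be as in Lemma
\ref{weights}, and take each of $s_i$ and $s_i^{-1}$ with multiplicity
$\lceil k\omega_i\rceil$. The resulting multiset has size at most $4k$ and gap
at least $\ep_0^2/4$.
\end{proof}

\section{The range of $k$}\label{range}

Let $H$ be a non-abelian finite simple group. By a theorem of Hall \cite{Hall},
a $d$-tuple generates $H^m$ if and only if its $m$ projections are generating
$d$-tuples of $H$ lying in distinct $\operatorname{Aut}(H)$-orbits. Let $m_d$
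be the number of these orbits. Appending an arbitrary element to a generating
tuple shows that $m_{d+1}\geq|H|\,m_d$. Hence, for $d\geq2$, we have
$m_d\geq|H|^{d-2}$ and $d(H^{m_d})=d$.

We take $H=SL_n(\F_2)$, so that $H^m=EL_n(\F_2^m)$. The phenomenon in part (a)
below was observed in \cite{LS}.

\begin{prop}
Let $n\geq3$, $d\geq2$ and $\Gamma=SL_n(\F_2)^{m_d}$.
\begin{enumerate}
\item[(a)] If $d=2$, then $\kappa_2(\Gamma)\leq2/\sqrt n$.
\item[(b)] If $n=3$, $d$ is large and $k=d+\lfloor\sqrt d\rfloor$, then
$\kappa_k(\Gamma)^2\ll(1-d/k)/\log d$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Every generating pair of $\Gamma$ has a projection which, up to an
automorphism, consists of the cyclic permutation matrix and $e_{12}(1)$. In
$\ell^2(\F_2^n\setminus\{0\})$, the unit vector $n^{-1/2}\sum_i\delta_{e_i}$ is
fixed by the first of these and moved by $\sqrt{2/n}$ by the second. Its
component orthogonal to the constants has squared norm
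$1-n/(2^n-1)\geq1/2$.

(b) Here $|H|=168$. Let $S$ be a $k$-tuple in $\Gamma$, which we view as a list
of $m_d$ points of $H^k$. Let $\omega_i$ be as in Lemma \ref{weights}. The set
$J=\{i:\omega_i\leq2/k\}$ has at least $k/2$ elements. At least
$168^{d-2-k+|J|}$ of our points agree with one another outside $J$. Put
$w=\lceil20\sqrt d/\log d\rceil$. For large $d$,
$$\binom{|J|}{w}\geq\left(\frac{|J|}{w}\right)^w\geq d^{w/2}
\geq e^{10\sqrt d}>168^{k-d+2}.$$
So the Hamming balls of radius $w$ in $H^J$ around these points are not
pairwise disjoint. Hence two of the points differ in at most $2w$ places, all
in $J$. The other members of $S$ lie in the proper subgroup of $\Gamma$ on
which the two corresponding coordinates agree. By Lemmas \ref{basic}(d) and
\ref{weights},
$$\kappa(\Gamma,S)^2\leq4\cdot2w\cdot\frac2k\ll\frac{1-d/k}{\log d}.\qedhere$$
\end{proof}

\end{document}
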